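\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\Vol}{Vol}

\begin{document}
\title[Localization in random hypergraphs]{Localization in random hypergraphs with too many copies of a fixed hypergraph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H$ be an $r$-uniform hypergraph of maximum degree $\Delta\ge2$. We study the event that the binomial random hypergraph $G^{(r)}(n,p)$ has at least $1+\delta$ times the expected number of copies of $H$. For every $H$, and throughout the range $n^{-1/\Delta}\ll p\ll1$, we prove that the excess is carried by $O(n^rp^\Delta)$ edges lying in a bounded number of product sets of comparable size. We also find the first-order asymptotics of the logarithm of the probability, in terms of a variational problem that involves neither $n$ nor $p$. This settles a conjecture of Liu and Zhao. Unions of their ``mixed hubs'' are always asymptotically optimal, and their formula is correct for small $\delta$. However, the formula is false in general, for every $r\ge3$.
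\end{abstract}

\maketitle

\section{Introduction}

The binomial random hypergraph $G^{(r)}(n,p)$ is generated by keeping each $r$-element subset of $[n]=\{1,\dots,n\}$ as an edge, independently, with probability $p$. The number of copies of a fixed $r$-uniform hypergraph (or \emph{$r$-graph}) $H$ is a polynomial in independent variables, and its typical behavior is well understood. Its upper tail is more delicate, because a few well-placed edges can create as many copies as all the others together.

For $r=2$ this is the ``infamous upper tail'' of Janson and Ruci\'nski \cite{JR}. Janson, Oleszkiewicz and Ruci\'nski \cite{JOR} found the exponent up to a logarithmic factor. For slowly vanishing $p$, Chatterjee and Dembo \cite{CD} reduced the sharp question to an entropic variational problem. That problem was solved by Lubetzky and Zhao \cite{LuZ} for cliques, and by Bhattacharya, Ganguly, Lubetzky and Zhao \cite{BGLZ} in general: the best strategies plant a clique, a hub, or both. Harel, Mousset and Samotij \cite{HMS} introduced a combinatorial method that reaches much smaller $p$. See \cite{BB,BK,CHMS} for later developments.

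Much less is known for $r\ge3$. Cook, Dembo and Pham \cite{CDP} proved the reduction to an entropic variational problem in a polynomial range of $p$. Liu and Zhao \cite{LZ} observed that cliques and hubs no longer suffice, introduced intermediate structures called \emph{mixed hubs}, and conjectured a formula for the rate of every $H$. They proved it for cliques and for one $3$-graph on six vertices. Cook and Nguyen \cite{CN} confirmed it for further families, including complete $r$-partite $r$-graphs, tight cycles and the Fano plane. To our knowledge, even the existence of a limiting rate has not been established for general $H$.

In this work we determine the rate for every $H$ of maximum degree $\Delta\ge2$, whenever $n^{-1/\Delta}\ll p\ll1$. We also describe the conditioned hypergraph. The answer is a corrected form of the conjecture of Liu and Zhao, and we show by an explicit example that the correction is needed.

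The plan of the proof comes from the work of Chatterjee and Harel \cite{CH} on random geometric graphs with too many edges. There, the bulk of the graph cannot produce the excess. The exceptional region that does produce it can be specified so cheaply that a union bound costs nothing, and its shape is dictated by near equality in the isodiametric inequality. A hypergraph has no ambient geometry, and the role of the isodiametric inequality is taken here by Finner's generalization \cite{Finner} of the Loomis--Whitney inequality. We dispose of the bulk by the moment argument of \cite{JOR}, in the form given in \cite{HMS}. Our treatment of Finner's inequality is related to the entropy arguments of Friedgut and Kahn \cite{FK} and of Ellis, Friedgut, Kindler and Yehudayoff \cite{EFKY}. The latter paper studies sets that are within a factor close to $1$ of equality, whereas we must allow an arbitrarily large factor.

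\section{Definitions and Main Results}

Fix $r\ge2$ and an $r$-graph $H=(V,E)$ of maximum degree $\Delta\ge2$. A vertex of $H$ is \emph{full} if its degree is $\Delta$. Let $G=G^{(r)}(n,p)$, and let $X=X(G)$ be the number of injections $V\to[n]$ that map edges of $H$ to edges of $G$. We assume throughout that
\begin{equation}\label{range}
n^{-1/\Delta}\ll p\ll1,
\end{equation}
and we write
\[
\eps:=p^\Delta,\qquad \lambda:=\log(1/p),\qquad s_n:=\frac{\eps n^r\lambda}{r!},\qquad
\cL_n(\delta):=\{X\ge(1+\delta)\EE X\}.
\]
Thus $\eps\to0$ and $\eps n\to\infty$.

A \emph{template} $\fM=(I,t,c,M)$ consists of
\begin{itemize}
\item a finite set $I$ of \emph{parts};
\item \emph{exponents} $t_i\in[0,1]$ and \emph{widths} $c_i>0$ for $i\in I$, with $\sum_{i:t_i=0}c_i=1$;
\item a set $M\subset I^r$, invariant under permutations of the coordinates, such that $t_{i_1}+\dots+t_{i_r}=1$ for all $(i_1,\dots,i_r)\in M$.
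\end{itemize}
A template is an instruction for planting edges: give part $i$ about $c_i\eps^{t_i}n$ vertices, and include every $r$-set whose list of parts is in $M$. Each element of $M$, together with its permutations, describes a mixed hub.

A map $\varphi:V\to I$ is \emph{admissible} if every $u$ with $t_{\varphi(u)}>0$ is full, and every edge containing such a $u$ is mapped into $M$. Let $F_\varphi\subset E$ be the set of these edges. Double counting gives
\begin{equation}\label{double}
\sum_{u\in V}t_{\varphi(u)}=|F_\varphi|/\Delta .
\end{equation}
The \emph{weight} of $\varphi$ is $\prod_{u}c_{\varphi(u)}$, and the weight of a tuple $(i_1,\dots,i_r)$ is $c_{i_1}\cdots c_{i_r}$. Let $W(\fM)$ be the total weight of the admissible maps, and let $\Vol(\fM)$ be the total weight of $M$. The maps with $F_\varphi=\emptyset$ contribute exactly $1$ to $W(\fM)$. Define
\[
\rho_H(\delta):=\inf\{\Vol(\fM):W(\fM)\ge1+\delta\}.
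\]

Finally, a \emph{box} is a subset of $[n]^r$ of the form $\prod_TA_T$, where $T$ runs over a partition of $[r]$ into at least two blocks and $A_T\subset[n]^T$. We identify an $r$-graph $S$ on $[n]$ with the set of all orderings of its edges, and write $e(S)$ for its number of edges.

\begin{theorem}\label{thmStructure}
For all $\delta,\gamma>0$ there is a constant $K$ such that the following holds. Conditionally on $\cL_n(\delta)$, with probability tending to one, $G$ contains an $r$-graph $S$ such that
\begin{enumerate}
\item $\bigl|r!\,e(S)/(\eps n^r)-\rho_H(\delta)\bigr|\le\gamma$;
\item $S$ is covered by at most $K$ boxes, each with at most $K\eps n^r$ elements;
\item deleting the edges of $S$ removes the excess: $X(G\setminus S)\le(1+\gamma)\EE X$.
\end{enumerate}
\end{theorem}

Since $\Delta\ge2$, the set $S$ contains a vanishing fraction of the edges of $G$. The same analysis gives the upper tail large deviation principle.

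\begin{theorem}\label{thmLDP}
The function $\rho_H$ is positive, finite, continuous and strictly increasing on $(0,\infty)$. For every $\delta>0$,
\[
\lim_{n\to\infty}\frac{-\log\PP[X\ge(1+\delta)\EE X]}{n^rp^\Delta\log(1/p)}=\frac{\rho_H(\delta)}{r!}.
\]
\end{theorem}

We now compare this with the conjecture of \cite{LZ}, which we paraphrase in our notation. Call a template \emph{compatible} if distinct parts have distinct exponents, so that the width is a function of the exponent. Let $\rho_H^{\mathrm c}(\delta)\ge\rho_H(\delta)$ be the infimum restricted to compatible templates. Liu and Zhao conjectured that the rate is obtained by optimizing over compatible collections of mixed hubs. They count only those maps $\varphi$ that they call stable, so their value is at least $\rho_H^{\mathrm c}(\delta)$.

Let $i_H(\theta):=\sum_J\theta^{|J|}$, where $J$ runs over the sets of full vertices that meet each edge at most once, including the empty set.

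\begin{theorem}\label{thmRate}
\textup{(a)} For every $H$ there is $\delta_0>0$ such that, for $0<\delta\le\delta_0$,
\[
\rho_H(\delta)=\rho_H^{\mathrm c}(\delta)=r\theta,\qquad\text{where $\theta>0$ solves } i_H(\theta)=1+\delta .
\]
\textup{(b)} For every $r\ge3$ there is a connected $r$-graph $H$, with $19$ edges and $\Delta=3$, such that $\rho_H^{\mathrm c}(\delta)>1.03\,\rho_H(\delta)$ for all sufficiently large $\delta$.
\end{theorem}

In part (a) the optimal structure is a single ordinary hub, which is among the structures of \cite{LZ}. Part (b) disproves the conjecture. Theorem \ref{thmLDP} shows that it becomes true once compatibility and stability are dropped.

We note two limits of these results. The infimum defining $\rho_H$ runs over templates of unbounded size, and we do not know whether it is always attained. We also say nothing about $p=O(n^{-1/\Delta})$, where a part of exponent $1$ would have a bounded number of vertices, or none.

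\section{The Planted Model}

For a finite set $J$, let $m$ denote the uniform probability measure on $[n]^J$. In particular $m(S)=r!\,e(S)/n^r$ for an $r$-graph $S$. For $x\in[n]^V$ and $J\subset V$, write $x_J$ for the restriction of $x$ to $J$. For $F\subset E$ put
\[
Z_F(S):=\{x\in[n]^V:x_e\in S\text{ for all }e\in F\},
\]
and define
\[
Q(S):=\sum_{F\subset E}p^{-|F|}\,m(Z_F(S)).
\]
Let $\mu:=n^{|V|}p^{|E|}$, so that $\EE X=(1-o(1))\mu$. The quantity $Q(S)$ controls the effect of planting $S$:
\begin{equation}\label{plant}
\EE[X\mid S\subset G]\le\sum_{x\in[n]^V}\prod_{e\in E}\bigl(p+1_{\{x_e\in S\}}\bigr)=\mu\,Q(S).
\end{equation}

We use the following case of Finner's inequality.

\begin{theorem}[\cite{Finner}]\label{Finner}
Let $F\subset E$. For each $u\in V$ let $\Omega_u$ be a finite set with a finite measure, which is a probability measure if $u$ lies in fewer than $\Delta$ edges of $F$. Write $|\cdot|$ for the product measures. If $U_e\subset\prod_{u\in e}\Omega_u$ for $e\in F$, then
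\[
\Bigl|\Bigl\{x\in\prod_{u\in V}\Omega_u:x_e\in U_e\text{ for all }e\in F\Bigr\}\Bigr|\le\prod_{e\in F}|U_e|^{1/\Delta}.
\]
\end{theorem}

In particular,
\begin{equation}\label{FinnerS}
m(Z_F(S))\le m(S)^{|F|/\Delta}.
\end{equation}

The main results will follow from two statements about $Q$. The first is probabilistic, and the second is deterministic.

\begin{theorem}\label{thmProb}
Fix $a>0$ and $0<\gamma<\delta$. Let $\mathcal G_n$ be the event that $G$ contains an $r$-graph $S$ with $m(S)\le a\eps$ and $Q(S)\ge1+\delta-\gamma$. Then
\[
\PP[\cL_n(\delta)\cap\mathcal G_n^c]\le\exp\bigl(-(a-o(1))s_n\bigr).
\]
\end{theorem}

\begin{theorem}\label{thmDet}
Fix $a,\delta>0$. Suppose that for infinitely many $n$ there is an $r$-graph $S$ on $[n]$ with $m(S)\le a\eps$ and $Q(S)\ge1+\delta$. Then $\rho_H(\delta')\le a$ for every $\delta'\in(0,\delta)$.
\end{theorem}

\section{Outline of the Proof}

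Suppose that $m(S)$ is of order $\eps$. Then $F$ contributes to $Q(S)$ only if \eqref{FinnerS} is sharp up to a bounded factor. In Section \ref{secProb} we show that this forces a product structure: the useful edges of $S$ lie in a few boxes of measure about $\eps$. The bounds are polynomial, so they remain useful when $m(S)$ is as large as $\lambda^2\eps$. A moment argument produces an $S$ of at most that size. There are only $e^{o(s_n)}$ choices for its boxes, and each edge placed inside them costs $(1-o(1))\lambda$. This gives Theorem \ref{thmProb}.

In Section \ref{secDet} we turn $S$ into a template. The natural exponent of a vertex is read off from the size of the side of the box containing it. The difficulty is that a side may be a sparse set of tuples with no product structure of its own. We show that, after discarding a small set, each edge splits in a unique way into indecomposable pieces. We then give every piece private copies of its vertices.

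Section \ref{secLDP} proves Theorems \ref{thmStructure} and \ref{thmLDP}, and Section \ref{secRate} proves Theorem \ref{thmRate}.

\section{Analysis of the Planted Model}\label{secProb}

In this section $C$ denotes a constant that depends only on $H$ and may change from line to line.

\subsection{Near Equality in Finner's Inequality}

Let $\emptyset\ne F\subset E$. Call a vertex \emph{free} if it lies in fewer than $\Delta$ edges of $F$. An \emph{$F$-frame} is a product $P=\prod_TA_T\subset[n]^V$, with $A_T\subset[n]^T$, over a partition of $V$ such that
\begin{itemize}
\item every block has at most $r-1$ elements;
\item every edge of $F$ is a union of blocks;
\item every free vertex is a block by itself, with factor $[n]$.
\end{itemize}
For $e\in F$, the set $P_e:=\prod_{T\subset e}A_T$ is a box. Each block that is not free lies in exactly $\Delta$ edges of $F$, so
\begin{equation}\label{frame}
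\prod_{e\in F}m(P_e)=m(P)^\Delta .
\end{equation}

\begin{lem}\label{inverse}
Let $K\ge2$ and $m(S)\le K\eps$. Suppose that $Z\subset Z_F(S)$ and $m(Z)\ge p^{|F|}/K$. Then there is an $F$-frame $P$ such that $m(P_e)\le K^C\eps$ for all $e\in F$, and $m(Z\cap P)\ge K^{-C}p^{|F|}$.
\end{lem}

\begin{proof}
Make each free vertex a block. Put two other vertices in the same block if they lie in the same edges of $F$. Since $\Delta$ is the maximum degree, a block that is not free equals the intersection of the $\Delta$ edges containing it. As $\Delta\ge2$, it has at most $r-1$ elements.

Let $\nu$ be the uniform probability measure on $Z$. For $J\subset V$, let $g_J$ be the density, with respect to $m$, of the marginal of $\nu$ on $[n]^J$. Then
\[
\EE_\nu\frac{g_J\,g_{J'}}{g_{J\cup J'}\,g_{J\cap J'}}\le1,\qquad
\EE_\nu\frac{g_J}{g_{J\cup J'}}\le1,\qquad
\EE_\nu\frac1{K\eps\,g_e}\le1
\]
for all $J,J'\subset V$ and $e\in F$. The first two bounds hold because $g_Jg_{J'}/g_{J\cap J'}$ and $g_J$ are probability densities on $[n]^{J\cup J'}$. The third holds because $g_e$ is supported on $S$. By Markov's inequality, there is a set $Z'\subset Z$ with $\nu(Z')\ge1/2$ on which all these ratios are at most $C$.

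Write $\alpha\lesssim\beta$ for $\alpha\le\beta+C\log K$, and $\alpha\approx\beta$ if $\alpha\lesssim\beta\lesssim\alpha$. Fix $x\in Z'$, and set
\[
L:=\log(1/\eps),\qquad d_J:=\log g_J(x_J),\qquad D(T\mid J):=d_{T\cup J}-d_J.
\]
For $J\subset J'\subset V\setminus T$ and $e\in F$, we have
\[
0\lesssim D(T\mid J)\lesssim D(T\mid J'),\qquad d_e\gtrsim L,\qquad d_V=-\log m(Z)\lesssim\frac{|F|L}{\Delta}.
\]
Order the blocks in any way. Let $J_T$ be the union of the blocks preceding $T$, and let $\deg T$ be the number of edges of $F$ containing $T$. Telescoping gives
\begin{align*}
d_V-\frac1\Delta\sum_{e\in F}d_e
&=\sum_T\Bigl(1-\frac{\deg T}{\Delta}\Bigr)D(T\mid J_T)\\
&\quad+\frac1\Delta\sum_{e\in F}\sum_{T\subset e}\bigl[D(T\mid J_T)-D(T\mid J_T\cap e)\bigr].
\end{align*}
The left side is $\lesssim0$, and every term on the right is $\gtrsim0$. Hence every term is $\approx0$, and $d_e\approx L$ for all $e\in F$.

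The order was arbitrary, so $J_T$ can be any union $J$ of blocks other than $T$. If $T$ is free, we obtain $D(T\mid J)\approx0$, and in particular $d_T\approx0$. Otherwise $D(T\mid J)\approx D(T\mid J\cap e)$ for each edge $e\supset T$. Using these edges one after another gives $D(T\mid J)\approx D(T\mid\emptyset)=d_T$. Telescoping again, we find that at every point of $Z'$,
\begin{equation}\label{flat}
d_V\approx\sum_Td_T,\qquad\sum_{T\subset e}d_T\approx L\ \ (e\in F),\qquad d_T\approx0\ \ (T\text{ free}).
\end{equation}

Let $\pi$ be the product of the marginals of $\nu$ on the blocks. By \eqref{flat}, the measures $\nu$ and $\pi$ agree on $Z'$ up to a factor $K^C$. Thus $\pi(Z')\ge K^{-C}$. Let $b$ be the number of blocks, and sample $x,y$ independently from $\pi$. Form $2^b$ points by choosing $x_T$ or $y_T$ in each block. By $b$ applications of the Cauchy--Schwarz inequality, all of them lie in $Z'$ with probability at least $\pi(Z')^{2^b}$. We may therefore fix $x$ so that the set $Y$ of those $y$ for which this happens has $\pi(Y)\ge K^{-C}$. Note that $x\in Z'$ and $Y\subset Z'$.

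For each block $T$ that is not free, let $A_T$ be the projection of $Y$ to $[n]^T$. This defines a frame $P\supset Y$, and
\[
m(Z\cap P)\ge\nu(Y)\,m(Z)\ge K^{-C}p^{|F|}.
\]
Let $y\in Y$ and take an edge $e\supset T$. Apply the middle relation of \eqref{flat} at $x$, and at the point obtained from $x$ by replacing $x_T$ with $y_T$. This gives $g_T(y_T)\ge K^{-C}g_T(x_T)$. Since $g_T$ is a probability density, $m(A_T)\le K^C/g_T(x_T)$. Multiplying over the blocks of an edge and using \eqref{flat} at $x$, we get $m(P_e)\le K^C\eps$.
\end{proof}

\begin{coro}\label{cover}
There is a constant $C_0=C_0(H)$ such that the following hold whenever $K\ge2$ and $m(S)\le K\eps$.
\begin{enumerate}
\item For each nonempty $F\subset E$, the set $Z_F(S)$ is covered, up to a set of measure at most $p^{|F|}/K$, by at most $K^{C_0}$ $F$-frames $P$ satisfying $m(P_e)\le K^{C_0}\eps$ for all $e\in F$.
\item There is an $r$-graph $S'\subset S$ with $Q(S')\ge Q(S)-2^{|E|}/K$ that is covered by at most $K^{C_0}$ boxes, each of measure at most $K^{C_0}\eps$.
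\end{enumerate}
\end{coro}

\begin{proof}
Apply Lemma \ref{inverse} repeatedly to the part of $Z_F(S)$ not yet covered. Each step covers a new set of measure at least $K^{-C}p^{|F|}$, while $m(Z_F(S))\le K^{|E|}p^{|F|}$ by \eqref{FinnerS}. This proves (1).

For (2), let $B$ be the union of the boxes $P_e$, over all these frames, all their edges $e$, and all orderings of $e$. Put $S':=S\cap B$. Every covered point of $Z_F(S)$ lies in $Z_F(S')$.
\end{proof}

\subsection{Large Deviation Estimates}

\begin{proof}[Proof of Theorem \ref{thmProb}]
Put $q:=1+\delta-\gamma/2$. Following \cite{HMS}, call an $r$-graph $S$ a \emph{seed} if $m(S)\le\lambda^2\eps$ and $Q(S)\ge q$.

We first show that the excess cannot arise without a seed. Let $\ell:=\lfloor\lambda s_n/|E|\rfloor$, so that a union of $\ell$ copies of $H$ has measure at most $\lambda^2\eps$. Call a sequence of labelled copies of $H$ in the complete $r$-graph \emph{tame} if the union of each initial segment has $Q<q$. The empty sequence is tame. Let $N_j$ be the number of tame sequences of length $j$ contained in $G$. Summing over the last copy and using \eqref{plant}, we get $\EE N_{j+1}\le q\mu\,\EE N_j$. If $G$ contains no seed, then $N_\ell=X^\ell$. By Markov's inequality,
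\begin{equation}\label{noseed}
\PP[\cL_n(\delta),\ G\text{ contains no seed}]\le\Bigl(\frac{q\mu}{(1+\delta)\EE X}\Bigr)^{\ell}\le e^{-c\lambda s_n}
\end{equation}
for some $c>0$ and all large $n$. This is negligible, since $\lambda\to\infty$.

Now suppose that $G$ contains a seed. Corollary \ref{cover}(2), with $K=\lambda^2$, gives $S'\subset G$ with $Q(S')\ge1+\delta-\gamma$ for large $n$. It is covered by at most $\lambda^{2C_0}$ boxes of measure at most $\lambda^{2C_0}\eps$. Put $\eta:=\lambda^{-2C_0-1}$. In each box, replace every factor of measure greater than $\eta$ by the whole space. The union $B$ of the enlarged boxes has $m(B)\le\lambda^C\eps$.

We count the possible sets $B$. Let $h$ be the binary entropy function. For $j\le r-1$, at most $\exp(n^{r-1}h(\eta))$ subsets of $[n]^j$ have measure at most $\eta$. So the logarithm of the number of possible $B$ is at most
\[
\lambda^{2C_0}\bigl(C+rn^{r-1}h(\eta)\bigr)=o(n^{r-1})=o(s_n).
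\]
Here we used $\lambda\le\log n$ and $\eps n\to\infty$.

If $\mathcal G_n$ fails, then $m(S')>a\eps$. Hence $G$ has at least $k:=\lceil a\eps n^r/r!\rceil$ edges with an ordering in $B$. For a given $B$, this has probability at most
\[
\Bigl(\frac{e\,m(B)\,n^rp}{k}\Bigr)^k\le\exp\bigl(-k(\lambda-O(\log\lambda))\bigr)=\exp\bigl(-(a-o(1))s_n\bigr).
\]
The union bound over $B$, together with \eqref{noseed}, completes the proof.
\end{proof}

\section{Moving from Hypergraphs to Templates}\label{secDet}

To avoid passing repeatedly to subsequences, fix a free ultrafilter on the infinite set of values of $n$ in Theorem \ref{thmDet}. In this section, subsets of $[n]^J$ depend on $n$. Limits and the symbols $O$, $o$, $\asymp$ refer to the ultrafilter, and a statement holds if it holds for a set of $n$ in the ultrafilter. A finite family has a number of members that does not depend on $n$. Any two positive sequences $f,g$ satisfy exactly one of $f=o(g)$, $f\asymp g$ and $g=o(f)$.

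\subsection{Prime Sets}

A \emph{rectangle} in $[n]^J$ is a product $B\times B'$ corresponding to a splitting of $J$ into two nonempty sets. A nonempty set $A\subset[n]^J$ is \emph{prime} if
\[
m(A\cap R)=o(m(A))\quad\text{for every rectangle $R$ with }m(R)=O(m(A)).
\]
By choosing the worst rectangle for each $n$, we see that this estimate is uniform over $m(R)\le Km(A)$, for each fixed $K$. If $|J|=1$, every nonempty set is prime. If $|J|\ge2$ and $A$ is prime, then $m(A)=o(1)$, because $[n]^J$ is a rectangle.

The next two lemmas show that factorization into primes is possible and essentially unique. The first is an exhaustion argument of the kind used in concentration-compactness \cite{Lions}.

\begin{lem}\label{exist}
Let $A\subset[n]^J$ be nonempty, and fix $\eta>0$. Then $A$ is covered, up to a set of measure at most $\eta\,m(A)$, by finitely many products of prime sets, each product having measure $O(m(A))$. A product may have a single factor.
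\end{lem}

\begin{proof}
We use induction on $|J|$, the case $|J|=1$ being trivial. Let $\beta$ be the supremum of $\lim m(A\cap Y)/m(A)$ over finite unions $Y$ of rectangles of measure $O(m(A))$. Choose such unions $Y_1\subset Y_2\subset\cdots$ whose limits $\beta_j$ tend to $\beta$. Apply the induction hypothesis to both sides of each rectangle in $Y_j$. This shows that $Y_j$ can be covered by products of the required kind, up to an arbitrarily small fixed multiple of $m(A)$. If $\beta=1$, we are done.

Suppose that $\beta<1$. Let $j(n)$ be the largest $j\le n$ such that
\[
m(A\cap Y_j)\le(\beta+1/j)\,m(A).
\]
Every fixed $j$ satisfies this inequality, so $j(n)\to\infty$. The set $A_0:=A\setminus Y_{j(n)}$ therefore has $\lim m(A_0)/m(A)=1-\beta>0$. If $R$ is a rectangle of measure $O(m(A))$, then for each fixed $j$,
\[
\lim\frac{m(A_0\cap R)}{m(A)}\le\lim\frac{m((A\cap R)\setminus Y_j)}{m(A)}\le\beta-\beta_j .
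\]
Hence $A_0$ is prime. Finally, $A_0\cup Y_j$ covers $A$ up to a set of measure $(\beta-\beta_j+o(1))m(A)$. Taking $j$ large completes the proof.
\end{proof}

\begin{lem}\label{unique}
Let $R,R'\subset[n]^J$ be products of prime sets over two different partitions of $J$. If $m(R)\asymp m(R')$, then $m(R\cap R')=o(m(R))$.
\end{lem}

\begin{proof}
After exchanging $R$ and $R'$ if necessary, some block $T$ of $R$ meets at least two blocks of $R'$. Write $R=A\times A^*$, where $A\subset[n]^T$ is prime. (If $T=J$, then $A^*$ is the one-point space.) For $z\in A^*$, the slice $R'_z\subset[n]^T$ is a rectangle, possibly empty. The average of $m(R'_z)$ over $z\in A^*$ is at most $m(R')/m(A^*)=O(m(A))$.

Fix $K$. By Markov's inequality, $m(R'_z)\le Km(A)$ for all but a fraction $O(1/K)$ of the points $z\in A^*$. For these points, $m(A\cap R'_z)=o(m(A))$ uniformly. So $m(R\cap R')/m(R)\le O(1/K)+o(1)$. As $K$ is arbitrary, the lemma follows.
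\end{proof}

\subsection{Constructing the Template}

\begin{proof}[Proof of Theorem \ref{thmDet}]
Put $\gamma:=(\delta-\delta')/4$.

\emph{Step 1: frames with prime factors.} Apply Corollary \ref{cover}(1) with a fixed $K\ge\max\{2,a,2^{|E|}/\gamma\}$. By \eqref{frame}, each resulting $F$-frame has measure $O(p^{|F|})$. Apply Lemma \ref{exist}, with a sufficiently small $\eta$, to each factor whose block has at least two elements. Multiplying out gives finitely many new frames, with prime factors and with $m(P_e)=O(\eps)$. Discard the $F$-frames of measure $o(p^{|F|})$. We obtain finite families $\mathcal P_F$ of $F$-frames such that
\begin{equation}\label{kept}
\sum_{F\ne\emptyset}p^{-|F|}\,m\Bigl(Z_F(S)\cap\bigcup_{P\in\mathcal P_F}P\Bigr)\ge\delta-3\gamma .
\end{equation}
By \eqref{frame}, we now have
\begin{equation}\label{order}
m(P_e)\asymp\eps\qquad(P\in\mathcal P_F,\ e\in F).
\end{equation}

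\emph{Step 2: exponents.} Let $\mathcal A$ consist of all factors of all these frames, together with $[n]$. Group its members into \emph{scales} according to the order of magnitude of their measure, and let $\sigma(A)$ be the scale of $A$. A scale is \emph{smaller} than another if its order of magnitude is smaller. Denote the scale of $[n]$ by $0$. All members of scale $0$ are subsets of $[n]$, since prime sets of longer tuples have measure $o(1)$.

We claim that there are fixed numbers $t_\sigma$, with $t_0=0$ and $t_\sigma>0$ for $\sigma\ne0$, such that
\begin{equation}\label{sumone}
\sum_{T\subset e}t_{\sigma(A_T)}=1\qquad\Bigl(P=\prod_TA_T\in\mathcal P_F,\ e\in F\Bigr).
\end{equation}
Put $L:=\log(1/\eps)$ and $L_0:=0$. For $\sigma\ne0$, put $L_\sigma:=-\log m(A)$ for some $A$ of scale $\sigma$. All coordinates of the vector $(L,(L_\sigma)_{\sigma\ne0})$ tend to infinity. By \eqref{order}, this vector solves the fixed homogeneous linear system $\sum_{T\subset e}L_{\sigma(A_T)}=L$ up to errors $O(1)$. It is therefore at bounded distance from the space of exact solutions. So some exact solution has all coordinates positive. Dividing it by its first coordinate proves the claim. Every nonzero scale occurs in some equation \eqref{sumone}, so $t_\sigma\le1$.

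\emph{Step 3: splitting the edges.} Let $P=\prod_TA_T\in\mathcal P_F$. Call $x\in P$ \emph{regular for $P$} if both of the following hold.
\begin{enumerate}
\item[(i)] For each block $T$, no reordering of $x_T$ belongs to a member of $\mathcal A$ of scale smaller than $\sigma(A_T)$.
\item[(ii)] Let $e\in F$, $P'\in\mathcal P_{F'}$ and $e'\in F'$, and identify $e'$ with $e$ by any bijection. If $x_e\in P'_{e'}$, then $P_e$ and $P'_{e'}$ have the same partition.
\end{enumerate}
Condition (i) fails for a fraction $o(1)$ of $P$, by the definition of the scales. So does (ii), by \eqref{order} and Lemma \ref{unique}. Let $Z_F^*$ be the set of $x\in Z_F(S)$ that are regular for some $P\in\mathcal P_F$, and choose one such $P$ for each $x$. By \eqref{kept}, we can fix a single value of $n$ for which
\begin{equation}\label{kept2}
\sum_{F\ne\emptyset}p^{-|F|}\,m(Z_F^*)\ge\delta'.
\end{equation}
This $n$ stays fixed for the rest of the proof.

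Call a set $\alpha\subset[n]$ an \emph{atom} if some ordering of it belongs to a member of $\mathcal A$. Let $\sigma(\alpha)$ be the smallest scale of such a member. Let $x\in Z_F^*$, and let $T$ be a block of its frame. Either $T$ is a single vertex or it lies in an edge of $F$, so $x$ is injective on $T$. By (i), the image $x(T)$ is an atom of scale $\sigma(A_T)$.

Let $S^*\subset S$ consist of the edges $x(e)$, for all $F$, all $x\in Z_F^*$ and all $e\in F$. Such an edge is partitioned into the atoms $x(T)$, $T\subset e$. By (ii), this partition depends only on the edge, and not on the choice of $F$, $x$ and $e$.

\emph{Step 4: the template.} The parts are the pairs $(\alpha,z)$, where $\alpha$ is an atom and $z\in\alpha$. Set
\[
t_{(\alpha,z)}:=\frac{t_{\sigma(\alpha)}}{|\alpha|},\qquad c_{(\alpha,z)}:=\frac1n\,\eps^{-t_{(\alpha,z)}}.
\]
Atoms of scale $0$ are single vertices. So there are at most $n$ parts of exponent $0$, each of width $1/n$. If their total width is less than $1$, add one more part of exponent $0$ to make up the difference.

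Lift each edge of $S^*$ by replacing each of its vertices $z$ with $(\alpha,z)$, where $\alpha$ is the atom containing $z$ in the partition of that edge. Let $M$ consist of all orderings of the lifted edges. By \eqref{sumone}, the exponents in each tuple of $M$ sum to $1$. We have thus defined a template $\fM$. Each tuple of $M$ has weight $n^{-r}/\eps$, so
\[
\Vol(\fM)=m(S^*)/\eps\le a.
\]

Lift $x\in Z_F^*$ to the map $\varphi(u):=(x(T),x_u)$, where $T$ is the block containing $u$. Every edge of $F$ is mapped into $M$. If $t_{\varphi(u)}>0$, then $\sigma(A_T)\ne0$, so $u$ is not free. Thus $u$ is full, and all its edges are in $F$. It follows that $\varphi$ is admissible and $F_\varphi=F$. By \eqref{double}, its weight is
\[
n^{-|V|}\eps^{-|F|/\Delta}=n^{-|V|}p^{-|F|}.
\]
The map $\varphi$ determines both $x$ and $F$. Hence \eqref{kept2} gives $W(\fM)\ge1+\delta'$, and so $\rho_H(\delta')\le a$.
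\end{proof}

\section{Proof of the Large Deviation Principle and the Structure Theorem}\label{secLDP}

We begin with two facts about templates. The \emph{hub} of width $\theta$ has two parts $0$ and $1$, with exponents $0$ and $1$ and widths $1$ and $\theta$. Its set $M$ consists of the permutations of $(1,0,\dots,0)$. It satisfies
\begin{equation}\label{hub}
\Vol=r\theta,\qquad W=i_H(\theta).
\end{equation}

For a general template, let $x_j$ be the total weight of the tuples in $M$ whose entries of positive exponent are exactly the first $j$. Then $\Vol(\fM)=\sum_{j=1}^r\binom rjx_j$. For a set $J$ of full vertices, let $W_J$ be the total weight of the admissible maps with $\{u:t_{\varphi(u)}>0\}=J$. We apply Theorem \ref{Finner} with the widths as measures. For $u\in J$ let $\Omega_u$ be the set of parts of positive exponent, and for $u\notin J$ the set of parts of exponent $0$. This gives
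\begin{equation}\label{WJ}
W_J\le\prod_{e\in E:\,e\cap J\ne\emptyset}x_{|e\cap J|}^{1/\Delta}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thmLDP}]
The function $\rho_H$ is finite by \eqref{hub} and positive by \eqref{WJ}. Replacing each $c_i$ by $b^{t_i}c_i$ multiplies the volume by $b$. By \eqref{double}, it multiplies the weight of $\varphi$ by $b^{|F_\varphi|/\Delta}$. If $F_\varphi\ne\emptyset$, then $\Delta\le|F_\varphi|\le|E|$. Consequently
\[
b^{\Delta/|E|}\rho_H(\delta)\le\rho_H(b\delta)\le b\,\rho_H(\delta)\qquad(b\ge1).
\]
So $\rho_H$ is continuous and strictly increasing.

For the upper bound on the probability, let $0<a<\rho_H(\delta)$. Choose $\gamma\in(0,\delta/2)$ with $a<\rho_H(\delta-2\gamma)$. By Theorem \ref{thmDet}, the event $\mathcal G_n$ of Theorem \ref{thmProb} is empty for all large $n$. Hence $\PP[\cL_n(\delta)]\le\exp(-(a-o(1))s_n)$.

For the lower bound, take a template with $W(\fM)>1+\delta$. Choose disjoint sets $V_i\subset[n]$ with $|V_i|=(c_i+o(1))\eps^{t_i}n$. By \eqref{range} this is possible, and all the sizes tend to infinity. Let $S$ consist of the $r$-sets with an ordering in $V_{i_1}\times\dots\times V_{i_r}$ for some $(i_1,\dots,i_r)\in M$. Then
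\[
\PP[S\subset G]=p^{e(S)}=\exp\bigl(-(\Vol(\fM)+o(1))s_n\bigr).
\]
Let $\varphi$ be admissible. By \eqref{double}, the number of injections sending each $u$ into $V_{\varphi(u)}$ is
\[
(1+o(1))\,n^{|V|}p^{|F_\varphi|}\prod_uc_{\varphi(u)}.
\]
Given $S\subset G$, each of them is a copy of $H$ with probability at least $p^{|E|-|F_\varphi|}$. Therefore $\EE[X\mid S\subset G]\ge(W(\fM)-o(1))\mu$. Since $X\le n^{|V|}$,
\[
\PP[\cL_n(\delta)\mid S\subset G]\ge\bigl(W(\fM)-1-\delta-o(1)\bigr)p^{|E|}=e^{-o(s_n)}.
\]
By continuity of $\rho_H$, we can take $\Vol(\fM)$ arbitrarily close to $\rho_H(\delta)$. This completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmStructure}]
Write $\rho=\rho_H$. Choose $\eta>0$ smaller than each of $\gamma$, $\rho(\gamma)$ and $\rho(\delta)$. Then choose $\eta'\in(0,\delta/3)$ with $\rho(\delta-3\eta')>\rho(\delta)-\eta$.

By Theorems \ref{thmLDP} and \ref{thmProb}, with conditional probability tending to one, $G$ contains an $r$-graph $S_0$ with $m(S_0)\le(\rho(\delta)+\eta)\eps$ and $Q(S_0)\ge1+\delta-\eta'$. Apply Corollary \ref{cover}(2) with a large constant. This gives $S\subset S_0$ that satisfies (2) and has $Q(S)\ge1+\delta-2\eta'$. By Theorem \ref{thmDet}, for large $n$ every such $S$ has $m(S)\ge(\rho(\delta)-\eta)\eps$. This proves (1).

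There are $\exp(O(n^{r-1}))$ ways to choose $K$ boxes. So at most $\exp(O(\eps n^r))=e^{o(s_n)}$ $r$-graphs satisfy (2). For a fixed $S$, the event $\{S\subset G\}$ is independent of $G\setminus S$, and $X(G\setminus S)\le X(G)$. Hence the probability that $G$ contains an $S$ as above that violates (3) is at most
\[
e^{-(\rho(\delta)-\eta-o(1))s_n}\,\PP[\cL_n(\gamma)]=e^{-(\rho(\delta)+\rho(\gamma)-\eta-o(1))s_n}.
\]
Since $\eta<\rho(\gamma)$, this is $o(\PP[\cL_n(\delta)])$.
\end{proof}

\section{Evaluating the Rate Function}\label{secRate}

\subsection{Small Excess}

\begin{proof}[Proof of Theorem \ref{thmRate}\textup{(a)}]
Let $N$ be the number of full vertices, and put $a_0:=(N2^{-N}r^{-2})^\Delta<1$. By \eqref{hub}, it suffices to show that every template of volume $a\le a_0$ satisfies $W\le i_H(a/r)$. Put
\[
b:=\sum_{j\ge2}\binom rjx_j=a-rx_1.
\]
By \eqref{WJ}, the sets $J$ that meet each edge at most once contribute at most $i_H(x_1)$ to $W=\sum_JW_J$.

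Let $J$ be any other set with $W_J>0$, and take an admissible map counted by $W_J$. Some $u\in J$ has exponent less than $1$, so each of its $\Delta$ edges meets $J$ at least twice. Together these edges contribute a factor of at most $b$ to \eqref{WJ}. If $J$ meets more than $\Delta$ edges, it follows that $W_J\le b\,a^{1/\Delta}$.

Otherwise all vertices of $J$ lie in the same $\Delta$ edges, and $W_J\le x_{|J|}$. Partition the full vertices into classes $T$ according to the edges containing them. Each class has at most $r-1$ elements. The total contribution of these $J$ is at most
\[
\sum_T\sum_{j\ge2}\binom{|T|}jx_j\le\sum_T\sum_{j\ge2}\Bigl(\frac{|T|}r\Bigr)^j\binom rjx_j\le\Bigl(1-\frac1r\Bigr)\frac{Nb}r.
\]
Adding the three contributions and using $a\le a_0$, we obtain
\[
W\le i_H(x_1)+2^Nb\,a^{1/\Delta}+\Bigl(1-\frac1r\Bigr)\frac{Nb}r\le i_H(x_1)+\frac{Nb}r\le i_H(a/r).
\]
The last inequality holds because $i_H'\ge N$ on $[0,\infty)$.
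\end{proof}

\subsection{The Counterexample}

The example has two pieces. Each forces the exponent $1/2$ to appear, but they prefer different widths for it.

\begin{proof}[Proof of Theorem \ref{thmRate}\textup{(b)}]
Take fifteen vertices
\[
u_1,u_2,u_3,\qquad v_0,v_1,v_2,v_3,\qquad w,\qquad y_1,y_2,y_3,\qquad z_1,z_2,z_3,z_4,
\]
and the nineteen sets in the second column of the table below. In rows 2--4 the index $i$ runs over $\{1,2,3\}$, and $\{i,i',i''\}=\{1,2,3\}$. The last two columns are explained after the table.
\[
\begin{array}{c|l|c|c|c}
j&\text{sets}&\text{number }k_j&\text{positive exponents}&N_j\\ \hline
1&v_1v_2v_3&1&1/3,\ 1/3,\ 1/3&r(r-1)(r-2)/6\\
2&u_iv_iw&3&1/6,\ 1/3,\ 1/2&r(r-1)(r-2)\\
3&u_{i'}u_{i''}y_i&3&1/6,\ 1/6,\ 2/3&r(r-1)(r-2)/2\\
4&v_iy_i,\ v_0y_i&6&1/3,\ 2/3&r(r-1)\\
5&\text{pairs from }z_1,\dots,z_4&6&1/2,\ 1/2&r(r-1)/2
\end{array}
\]
Complete each set to an edge of size $r$ using new vertices. Then identify one new vertex in the edge through $v_0y_1$ with one new vertex in the edge through $z_1z_2$. The resulting $r$-graph $H$ is connected. The fifteen named vertices have degree $\Delta=3$, and all others have degree at most $2$.

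Let $\varphi$ be admissible for some template, with $F_\varphi=E$, and write $f(u):=t_{\varphi(u)}$. Then $f$ vanishes on the new vertices and sums to $1$ on each set in the table. Row 4 gives $f(v_i)=f(v_0)$. Rows 1 and 4 then give $f(v_i)=1/3$ and $f(y_i)=2/3$. Row 3 gives $f(u_i)=1/6$, row 2 gives $f(w)=1/2$, and row 5 gives $f(z_i)=1/2$. So the exponents are those shown in the table. The number $N_j$ counts the distinct orderings of the exponents in row $j$, padded with zeros to length $r$. For every $r\ge3$,
\begin{equation}\label{24}
N_2^2N_4=24\,N_1N_3N_5.
\end{equation}

For a positive vector $\xi\in\mathbb R^5$ with sum $19$, put
\[
\kappa(\xi):=19\prod_{j=1}^5(N_j/\xi_j)^{\xi_j/19}.
\]
We use the two vectors $k=(1,3,3,6,6)$ and $k':=(\frac12,4,\frac52,\frac{13}2,\frac{11}2)$.

\emph{An upper bound for $\rho_H$.} Take a part of exponent $0$ and width $1$. Take parts of exponent $i/6$ and width $c_i$ for $1\le i\le4$, and a second part of exponent $1/2$ and width $c_3'$. Let $M$ consist of all orderings of the five padded rows, where row 2 uses the first part of exponent $1/2$ and row 5 uses the second. The tuples in the five rows have weights
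\[
\omega_1=c_2^3,\qquad\omega_2=c_1c_2c_3,\qquad\omega_3=c_1^2c_4,\qquad\omega_4=c_2c_4,\qquad\omega_5=(c_3')^2.
\]
Solving in turn for $c_2,c_4,c_1,c_3,c_3'$, we can give these weights any positive values. Choose $\omega_j=bk_j/N_j$, so that $\Vol=19b$.

Map $w$ to the first part of exponent $1/2$, the vertices $z_i$ to the second, and every other vertex to the unique part with the required exponent. This map is admissible, and its weight is $\prod_j\omega_j^{k_j/3}$. Choose $b$ to make this weight equal to $\delta$. We obtain
\begin{equation}\label{up}
\rho_H(\delta)\le\kappa(k)\,\delta^{3/19}.
\end{equation}

\emph{A lower bound for $\rho_H^{\mathrm c}$.} Let $\delta\to\infty$, and consider a compatible template with $W\ge1+\delta$ and $\Vol\le\kappa(k')\delta^{3/19}$. By \eqref{WJ}, the maps with $F_\varphi\ne E$ have total weight at most $2^{15}\max\{1,\Vol\}^{18/3}=o(\delta)$. So there is an admissible map with $F_\varphi=E$, and by compatibility there is only one. Let $c_i$ be the width of the part of exponent $i/6$. Then
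\[
c_1^3c_2^4c_3^5c_4^3\ge(1-o(1))\delta .
\]
The set $M$ contains all orderings of the five padded rows. Their weights $\omega_j$ are as above, but now with $c_3'=c_3$. Comparing the powers of each $c_i$ shows that
\[
\prod_j\omega_j^{k'_j}=c_1^9c_2^{12}c_3^{15}c_4^9.
\]
By the weighted arithmetic--geometric mean inequality,
\[
\Vol\ge\sum_jN_j\omega_j\ge\kappa(k')\prod_j\omega_j^{k_j'/19}\ge(1-o(1))\,\kappa(k')\,\delta^{3/19}.
\]
Therefore
\begin{equation}\label{down}
\rho_H^{\mathrm c}(\delta)\ge(1-o(1))\,\kappa(k')\,\delta^{3/19}.
\end{equation}

Finally, $k'-k=\frac12(-1,2,-1,1,-1)$, so \eqref{24} gives
\[
\Bigl(\frac{\kappa(k')}{\kappa(k)}\Bigr)^{19}
=\sqrt{24}\,\prod_j\frac{k_j^{k_j}}{(k'_j)^{k'_j}}
=\frac{\sqrt{24}\cdot2^7\cdot3^6\cdot6^{12}}{5^{5/2}\cdot11^{11/2}\cdot13^{13/2}}=1.91\ldots
\]
This exceeds $1.03^{19}=1.75\ldots$, and the claim follows from \eqref{up} and \eqref{down}.
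\end{proof}

\end{document}
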